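\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newcommand{\A}{\mathbf{A}}
\newcommand{\Ade}{\mathbb{A}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\LL}{\mathbf{L}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fB}{\mathfrak{B}}
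\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\bd}{\boldsymbol{d}}
\newcommand{\bn}{\boldsymbol{n}}
\newcommand{\dep}{\langle\delta\rangle}
\newcommand{\hU}{\widehat{U}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\title[Curves on almost homogeneous varieties]{Motivic Euler product and curves on almost homogeneous varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $V$ be a smooth projective variety on which a connected linear algebraic group has a dense orbit with connected stabilisers. We show that the normalised class of the space of morphisms from a curve of arbitrary genus to $V$ converges, in the weight topology, to the motivic Euler product predicted by Manin's conjecture. The proof averages over bundles, and removes the average by moving the points where the curve meets the boundary.
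\end{abstract}
\maketitle

\section{Introduction}

Let $k$ be an algebraically closed field of characteristic zero, $C$ a smooth projective connected curve over $k$ of genus $g_C$, and $V$ a smooth projective variety over $k$. A morphism $f:C\to V$ has a multidegree $\delta\in\Pic(V)^\vee$. Given a dense open subset $U$ of $V$, let $U_\delta$ be the variety of morphisms of multidegree $\delta$ whose image meets $U$.

The motivic form of Manin's conjecture predicts that the class of $U_\delta$, suitably normalised, tends to a motivic Tamagawa number when $\delta$ moves away from the boundary of the dual of the effective cone. The question is due to Peyre \cite{Pey}; we refer to \cite{Fa2} for a detailed discussion.

Bourqui \cite{Bou09} treated rational curves on split toric varieties, by computing the leading term of the height zeta function in a ring of Chow motives. He also reports a result of Peyre for flag varieties. Bourqui's theorem was lifted to the ring of varieties in \cite{BDH}, and extended to multidegrees and to arbitrary genus in \cite{Fa2,Fa3,BF}. Equivariant compactifications of vector groups are treated, in the weight topology, in \cite{Bil,Fa1}, following \cite{CLL}. In all these cases a linear group has a dense orbit with connected stabilisers. We show that this hypothesis alone suffices.

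\begin{thm}\label{thm:main}
Let $G$ be a connected linear algebraic group acting on $V$ with a dense orbit $U$, and assume that the stabilisers of the points of $U$ are connected. Let $n$ be the dimension of $V$ and $\rho$ the rank of $\Pic(V)$. Put $\kappa=\kappa(\delta)=\delta\cdot\omega_V^{-1}$.
\begin{enumerate}
\item When $\dep\to+\infty$, the class $[U_\delta]\,\LL^{-\kappa}$ converges in the weight topology to
\begin{equation}\label{eq:tau}
\tau(V)=\LL^{n(1-g_C)}\left(\frac{[\Pic^0(C)]\,\LL^{1-g_C}}{\LL-1}\right)^{\rho}\ \prod_{v\in C}(1-\LL_v^{-1})^{\rho}\,\frac{[V_v]}{\LL_v^{\,n}}.
\end{equation}
\item Let $\Lambda$ be a rational polyhedral cone of dimension $\rho$ whose nonzero elements are interior to the dual of the effective cone. Put $\alpha(\Lambda)=\lim_{z\to1}(1-z)^\rho\sum_{\delta\in\Lambda}z^{\kappa(\delta)}$. For a suitable integer $a\geq1$, the series
$$\big(1-(\LL T)^a\big)^\rho\sum_{\delta\in\Lambda}[U_\delta]\,T^{\kappa(\delta)}$$
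converges at $T=\LL^{-1}$ to $a^\rho\,\alpha(\Lambda)\,\tau(V)$.
\end{enumerate}
\end{thm}

Let us explain the notation. We fix a projective embedding of $V$ and put $\dep=\inf(\delta\cdot D)/\deg D$, where $D$ runs over the nonzero effective divisors. On the dual of the effective cone, $\dep$ is comparable to the distance to the boundary. The symbol $\LL$ is the class of the affine line. The Euler product and the weight topology are recalled in subsection \ref{ss:weight}.

The group $G$ need be neither reductive nor solvable, there may be infinitely many orbits, and no condition is imposed on the boundary $V\setminus U$. In particular the theorem applies to every smooth projective compactification of a connected linear group which is equivariant on one side only. It implies that $U_\delta$ is irreducible of dimension $\kappa+n(1-g_C)$ for $\dep$ large. Over number fields, Takloo-Bighash, Tanimoto and Tschinkel \cite{TTT} have recently obtained Manin's conjecture for compactifications of solvable groups, of semisimple groups and of certain spherical spaces.

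The theorem has the following limits. Our weights are $\ell$-adic, as in \cite{Bou10}, whereas those of \cite{Bil,Fa1} are Hodge-theoretic. We do not claim convergence for the dimension filtration, which is known in the toric case. We say nothing about multidegrees near the boundary, nor about disconnected stabilisers.

The proof has three ingredients.
\begin{enumerate}
\item Bounds for the dimension of families of curves with special behaviour. They are in the spirit of \cite{Kol,LRT}.
\item An averaged form of the theorem, in which $V$ is replaced by its twists under principal bundles on $C$. It uses the universal torsor, as in \cite{Bou09}, and a mass formula of the kind found in \cite{BR}.
\item A proof that the answer is almost independent of the twist. A contact of the curve with the boundary is a Hecke modification of a bundle, and we let many contacts vary at once. Contacts are used in this way in \cite{BHM} for solvable groups and, in an arithmetic form, in \cite{TTT}. We obtain local acyclicity from Hecke modifications, an idea taken from \cite{BG}, and we use the dimension of the support of vanishing cycles as in \cite{Saw}.
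\end{enumerate}

Section \ref{sec:rappels} contains reminders. Sections \ref{sec:families}, \ref{sec:averages} and \ref{sec:hecke} develop the three ingredients. The theorem is proved in section \ref{sec:proof}.

\section{Some reminders and definitions}\label{sec:rappels}

We keep the hypotheses of Theorem \ref{thm:main} throughout. Since $V$ is unirational, it has no nonzero holomorphic form of positive degree, $\Pic(V)$ is free, $b_1(V)=0$ and $b_2(V)=\rho$. We denote by $D_\alpha$, $\alpha\in I$, the prime divisors contained in $V\setminus U$, and put $d_\alpha=\delta\cdot D_\alpha$. Let $D_\alpha^\circ$ be the open subset of $D_\alpha$ along which $V\setminus U$ is smooth. Unless otherwise stated, Lie algebras are denoted by the corresponding gothic letters.

\subsection{Weight topology and motivic Euler product}\label{ss:weight}

Let $\cM_k$ be the Grothendieck ring of $k$-varieties, localised at $\LL$. An element $a$ has \emph{weight at most $w$} if it has a model over a finitely generated subring $R\subset k$ such that $\#a(\F_q)=O(q^{w/2})$, uniformly over all homomorphisms $R\to\F_q$. By the theorems of Deligne and Chebotarev, this means that the $\ell$-adic realisation of $a$ has no part of weight greater than $w$. The weight topology is defined by this filtration, and limits are taken in the corresponding completion.

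For $a\in\cM_k$, the motivic Euler product $\prod_{v\in C}(1+a_vT)$ is an element of $\cM_k[[T]]$. Point counting sends it to the product of the $1+\#a(\F_{q_v})T^{\deg v}$ over the closed points $v$, where $q_v=q^{\deg v}$ (see \cite{Bil,BDH}). The element $a=(1-\LL^{-1})^\rho[V]\LL^{-n}-1$ has weight at most $-3$, so the coefficient of $T^j$ has weight at most $-j$. The value at $T=1$ is the product in \eqref{eq:tau}.

Let $\tau_q$ be the real number obtained from \eqref{eq:tau} by counting points. To prove part (1) of the theorem it suffices to show that, for every $r$ and for $\dep$ large in terms of $r$,
\begin{equation}\label{eq:goal}
q^{-\kappa}\,\#U_\delta(\F_q)=\tau_q+O(q^{-r}).
\end{equation}

\emph{The ring $R$ and the multiplicative constants in $O(\cdot)$ may depend on $\delta$. A quantity called bounded, or written $O(1)$ in an exponent, a degree or a dimension, is independent of $\delta$ and $q$.} We enlarge $R$ without comment. Thus the characteristic is as large as we wish, and a constructible statement about a family of finite type holds over $\F_q$ once it holds over $k$. In such a family a variety of dimension $d$ has $O(q^d)$ points.

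\subsection{The universal torsor}\label{ss:torsor}

Replacing $G$ by a central extension by a torus, we assume that the derived group of a Levi subgroup is simply connected. The stabilisers remain connected, and now $\Pic(G)=0$. Let $G_1$ be the common kernel of the characters of $G$. It is the semidirect product of a simply connected semisimple group and a unipotent group. The same holds for its connected normal subgroups and for the quotients by them.

Let $S$ be the torus with character group $\Pic(V)$, and $\cT\to V$ the universal torsor. We have $k[\cT]^\times=k^\times$ and $\Pic(\cT)=0$. The group $G\times S$ acts on $\cT$, transitively on the inverse image $\hU$ of $U$, with the same stabilisers as $G$ on $U$. The inverse image of $D_\alpha$ has an equation $s_\alpha\in k[\cT]$, and the $s_\alpha$ form a basis of $k[\hU]^\times/k^\times$. Hence $s=(s_\alpha)$ identifies $\hU/G_1$ with $\G_m^I$.

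Choose a subtorus $A\subset G\times S$ which acts simply transitively on $\G_m^I$, and put $\Gamma=A\ltimes G_1$. Choose $y_0\in\hU(k)$, with image $x_0\in U$. Then
$$\hU=\Gamma/H,\qquad H\subset G_1 .$$
Since $\Pic(\hU)=0$, every character of the stabiliser of $y_0$ in $G\times S$ extends to $G\times S$. Therefore $H$ is the common kernel of the characters of $G_{x_0}$. It is connected and has no nontrivial character.

The group $\Pic(H)=\Pic(G_{x_0})$ is dual to the fundamental group of the semisimple quotient of $H$. It embeds in $\Br(U)$ by \cite[Proposition 6.10]{San}. We have $\Br(V)=0$ by Bogomolov's theorem on connected stabilisers (see \cite{BoDH}). Consequently \emph{every nonzero $\beta\in\Pic(H)$ has a nonzero residue along some $D_\alpha$}.

\subsection{Bundles}

Over $k$ or $\F_q$, let $F$ be the function field of $C$, $\Ade$ its ring of ad\`eles, $\cO=\prod\cO_v$, and $\varpi_v$ a uniformiser at $v$. For each linear group we fix a faithful representation of determinant one. An element of $\Gamma(F_v)$ has \emph{order} at most $m$ if its entries have poles of order at most $m$. An element of $\Gamma(\Ade)$ has \emph{height} at most $h$ if the poles of its entries are bounded by a divisor of degree $h$.

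Put $K=\Gamma(\cO)$. An element $g\in\Gamma(\Ade)$ defines a bundle $P_g$, which depends on $Kg\Gamma(F)$. The bundles of height at most $h$ form a family of finite type. A subscript $P$ denotes twisting by $P$. When a place $w$ is given, $K(m)$ is the subgroup of $K$ of elements congruent to $1$ modulo $\varpi_w^m$. We use the same notation for other groups.

Line bundles on $V$ have a unique $G_1$-linearisation. Hence a section of $V_P$ has a multidegree whenever the characters of $G$ have degree zero on $P$. All sections considered below send the generic point of $C$ into $U_P$.

\section{Families of curves of bounded codimension}\label{sec:families}

\subsection{Freeness}

We work over $k$. A \emph{family} is an irreducible locally closed subvariety $\cF$ of $U_\delta$, and its \emph{defect} is $\kappa-\dim\cF$. It is \emph{dominant} if the evaluation map $\cF\times C\to V\times C$ is dominant.

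For general $f\in\cF$, let $\cE\subset f^*T_V$ be the subsheaf generated by $T_f\cF$. Its rank is the dimension of the closure $W_t$ of $\{f(t):f\in\cF\}$, for general $t\in C$. We have $\dim\cF\leq h^0(\cE)\leq\deg\cE+n$. So, if the defect is at most $b$,
\begin{equation}\label{eq:defect}
\deg(f^*T_V/\cE)\leq b+n.
\end{equation}

\begin{lemma}\label{lm:meet}
Let $\cF$ be dominant of defect at most $b$, and put $b_1=b+n$. Let $\Delta\subset V\times C$ be a prime divisor which dominates $C$, and $Z$ a proper closed subset of $\Delta$. The graph of a general $f\in\cF$ meets $\Delta\setminus Z$ transversally in at least $\dep/(1+b_1)-b_1$ points.
\end{lemma}

\begin{proof}
By \eqref{eq:defect}, $\cE$ has colength at most $b_1$. Let $\varphi$ be a nonzero regular function on an open subset of $V\times C$. Near a general $f$, the zeros of $\varphi$ along the graph keep constant multiplicities. Differentiating along $T_f\cF$ therefore lowers the order of a zero by at most $1$. It follows that differentiating $\varphi$ along any vector field tangent to $V$ lowers this order by at most $1+b_1$.

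Let $d$ be the degree of the fibres $\Delta_t$. Their multiplicities are at most $d$, so at each point some derivative of order at most $d$ of a local equation of $\Delta$ is nonzero. Hence the local intersection numbers of the graph with $\Delta$ are at most $d(1+b_1)$.

Since $H^1(V,\cO_V)=0$, the bundle $\cO(\Delta)$ is the exterior product of $\cO(\Delta_t)$ and an effective bundle on $C$. The total intersection number is thus at least $d\dep$, and there are at least $\dep/(1+b_1)$ points of intersection. The evaluation map is smooth at all but $b_1$ of them. On its smooth locus, the inverse image of $\Delta$ is reduced and that of $Z$ has codimension at least $2$. The lemma follows.
\end{proof}

We use the following consequence. Consider a rational function on $V\times C$ which does not come from $C$, or a nonzero rational relative $1$-form on $V\times C\to C$. It has a polar divisor which dominates $C$. Hence, along a general member $f$ of a dominant family of bounded defect, the number of its poles tends to infinity with $\dep$, uniformly in the function or the form. Here the form is viewed as a rational section of $f^*\Omega_V$.

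\begin{prop}\label{prop:free}
Let $b\geq0$. If $\dep$ is large, every family of defect at most $b$ is dominant, and its general member satisfies $H^1(f^*T_V(-E))=0$ for all effective divisors $E$ of degree at most $b$.
\end{prop}

\begin{proof}
We exclude $\dim W_t=j<n$ by induction on $j$, for all $b$ at once. Let $Q$ be the quotient of $f^*T_V/\cE$ by its torsion, and $\fm$ the kernel of the generically surjective map $\fg\otimes\cO_C\to Q$. By \eqref{eq:defect}, $\fm$ is a map of bounded degree from $C$ to a Grassmannian of $\fg$. Such maps depend on a bounded number of parameters. So, after increasing $b$, we may pass to a subfamily on which $\fm$ is constant. By the induction hypothesis this changes neither $j$ nor $Q$.

For general $t$ and general $x\in W_t$, the space $\fm_t$ consists of the elements of $\fg$ tangent to $W_t$ at $x$. It is therefore the Lie algebra of the connected stabiliser $M_t$ of $W_t$. The group $M_t$ has a dense orbit in $W_t$, and it contains $G_x$ because $G_x$ is connected. Thus $(gx,t)\mapsto\Ad(g)\fm_t$ is a well-defined rational map on $V\times C$.

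Along the members $gf$ of the dominant family $G\cdot\cF$, this map has bounded degree. By the consequence of Lemma \ref{lm:meet}, it depends on $t$ only. So $\fm_t$ is a proper ideal containing $\fg_x$ for all $x\in U$.

By Riemann--Roch, $\fm^\perp$ has a nonzero rational section with a single pole. It defines a relative $1$-form on $V\times C$. The map $(\fg\otimes\cO_C)/\fm\to Q$ is an isomorphism outside at most $b+n$ points, so this form has a bounded number of poles along $gf$. This is a contradiction, and dominance is proved.

Suppose now that for general $f$ there are $E$ and a nonzero $\xi\in H^0(f^*\Omega_V\otimes\omega_C(E))$. Let $\xi'$ be the image of $\xi$ in $H^0(\fg^\vee\otimes\omega_C(E))$. We pass to a subfamily of bounded defect on which $(E,\xi')$ is constant. It is dominant, so $\xi'(t)$ vanishes on $\fg_x$ for all $x\in U$. Hence $\xi'$ defines a relative $1$-form with a bounded number of poles along $f$, again a contradiction.
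\end{proof}

A \emph{contact of type $\alpha$} of a section of $V_P$ is a point of $C$ where it meets $(D_\alpha^\circ)_P$ transversally.

\begin{cor}\label{cor:jets}
For all $b$ and $h$ there is $b'$ such that the following holds for every $m\geq1$, when $\dep$ is large in terms of $b,h,m$. Let $P$ be a $G_1$-bundle of height at most $h$. Let $\cF$ be a family of sections of $V_P$, of multidegree $\delta$ and defect at most $b$, and let $\sigma\in\cF$ be general.
\begin{enumerate}
\item For all but $b'$ points $z\in C$, the map from $\cF$ to the $m$-jets at $z$ is submersive at $\sigma$.
\item Given a dense open subset of the variety of pairs (point of $C$, $m$-jet of a contact of type $\alpha$), the general $\sigma$ has at least $m$ contacts in this subset.
\end{enumerate}
\end{cor}

\begin{proof}
Trivialise $P$ outside $h$ points, so that $\sigma$ becomes a map $f:C\to V$. An equivariant vector bundle on $V$ is a quotient of a representation, after a twist by an ample bundle. So the multidegrees of $\sigma$ and $f$ differ by a bounded amount, and we may assume that $P$ is trivial.

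By Proposition \ref{prop:free}, $H^0(f^*T_V)$ maps onto the $m$-jets at any $b+n+1$ points, and $T_f\cF$ has codimension at most $b+n$ in it. This gives (1). The complement of the open subset in (2) has codimension at least $2$ in the space of all pairs (point, jet). So (2) follows from (1) and Lemma \ref{lm:meet}.
\end{proof}

\subsection{Unstable bundles}

Fix a Borel subgroup $B$ of $G$. We consider $B$-bundles whose degree $\bd$ lies in the coroot lattice and satisfies $\langle a,\bd\rangle\geq-2g_C$ for every simple root $a$. Here $\langle a,\bd\rangle$ is the degree of the line bundle attached to $a$. Put $|\bd|=\max_a\langle a,\bd\rangle$. Let $\cZ^{\bd}_\delta$ be the stack of pairs $(P,\sigma)$, where $P$ is such a bundle and $\sigma$ is a section of $V_P$ of multidegree $\delta$.

\begin{prop}\label{prop:cusp}
There is $c>0$ such that the following bounds hold whenever $\dep\geq0$.
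\begin{enumerate}
\item Over $k$, we have $\dim\cZ^{\bd}_\delta\leq\kappa-c|\bd|+O(1)$.
\item In all sufficiently large characteristics, independently of $\bd$, we have $\dim\cZ^{\bd}_\delta\leq\kappa+\sum d_\alpha-c|\bd|+O(1)$.
\end{enumerate}
\end{prop}

\begin{proof}
We begin with a remark. Let $V'\to V$ be an equivariant modification, with $V'$ smooth, which is an isomorphism over $U$. Let $\sigma'$ be the lift of $\sigma$. The map $\fg_P\to\sigma'^*T_{V'}$ has torsion cokernel. So the stack of pairs ($G$-bundle, section of the twist of $V'$) is smooth at $(P,\sigma')$, of dimension $\kappa-K_{V'/V}\cdot\sigma'+O(1)$. Moreover $h^0((\fg/\fb)_P)$ is bounded. Thus, at a general point of an irreducible substack of $\cZ_\delta^{\bd}$ of dimension $\kappa-b$,
\begin{equation}\label{eq:discrepancy}
K_{V'/V}\cdot\sigma'\leq b+O(1).
\end{equation}

Consider now a general point of a component of dimension $\kappa-b$. We may assume that $|\bd|-b$ exceeds a large constant, since otherwise there is nothing to prove. The deformations of $(P,\sigma)$ are governed by the complex $\fb_P\to\sigma^*T_V$. Its obstruction space is dual to
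$$W=H^0(\sigma^*\Omega_V\otimes\omega_C)\cap H^0\big((\fg/\fb)_P^\vee\otimes\omega_C\big).$$
Hence $\kappa-b\leq\kappa-h^1((\fg/\fb)_P)+\dim W+O(1)$. In other words, $W$ has codimension at most $b+O(1)$ in $H^0((\fg/\fb)^\vee_P\otimes\omega_C)$.

Let $Q$ be the maximal parabolic subgroup attached to a simple root of degree $|\bd|$, and put $\cN=(\fg/\mathfrak q)_P$. This bundle is an iterated extension of line bundles of degree at most $-|\bd|+O(1)$. By Riemann--Roch, the sections of $\cN^\vee\otimes\omega_C$ which lie in $W$ generate a subsheaf of colength at most $b+O(1)$. So the projection $\fg_P\to\cN$ factors through a map
$$\theta:\sigma^*T_V\longrightarrow\cN(E),\qquad\deg E\leq b+O(1).$$
In particular, at a general point of $C$, the stabiliser of $\sigma$ preserves the reduction of $P$ to $Q$. Let $\Theta$ be the set of fixed points of $G_{x_0}$ in $G/Q$, and define $\Psi:U\times\Theta\to G/Q$ by $\Psi(gx_0,p)=gp$. The reduction is then $\Psi(\sigma,\gamma)$ for some map $\gamma:C\to\Theta$.

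Stratify $\Theta$, and let $\Theta'$ be a smooth projective model, mapping to $\Theta$, of the stratum which contains the generic value of $\gamma$. On $V\times\Theta'$, the pull-back by $\Psi$ of the anticanonical system of $G/Q$ is a system of sections of $L\boxtimes M$. Here $L$ is effective, $M$ is nef, and the base ideal lies over $V\setminus U$. Therefore $-\deg\cN$ is at most the order of contact of $(\sigma,\gamma)$ with the base ideal. This is at most a constant times the order of contact of $\sigma$ with $V\setminus U$. Take for $V'$ a modification which makes the ideal of $V\setminus U$ invertible. By \eqref{eq:discrepancy}, the order of contact is at most a constant times $\sum d_\alpha+b+O(1)$. This proves (2).

Assume now that the characteristic is zero. Choose a rational connection $\nabla$ on the $G$-bundle for which $\sigma$ is horizontal. Locally write $\nabla=\nabla_0+a$, where $\nabla_0$ is regular and preserves the reduction to $Q$. Then $a\cdot\sigma=-\nabla_0\sigma$ is regular. The covariant derivative of the reduction is $\theta(a\cdot\sigma)$, so it is a global section of $\cN\otimes\omega_C(E)$. This bundle has no nonzero section. Hence $\gamma$ is constant.

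We fix $\gamma$, at a bounded cost in dimension, and take for $V'$ a resolution of the rational map $\Psi(\cdot,\gamma)$ on $V$. The pull-back of $\omega_{G/Q}^{-1}$ is the pull-back of an effective class on $V$ minus an exceptional divisor. This divisor is at most a constant multiple of $K_{V'/V}$, uniformly in $\gamma$ by noetherian induction on $\Theta$. Now \eqref{eq:discrepancy} gives (1).
\end{proof}

\section{Adelic averages}\label{sec:averages}

In this section we work over $\F_q$. For a connected normal subgroup $N$ of $\Gamma$ contained in $G_1$, we give $[N]=N(\Ade)/N(F)$ its invariant probability measure.

\subsection{Parametrisation of the morphisms}

Let $\fc\in S(\Ade)$ satisfy $|\chi(\fc)|=q^{-\delta\cdot\chi}$ for all $\chi\in\Pic(V)$. There are $h_C^\rho$ classes of such $\fc$ modulo $S(F)S(\cO)$, where $h_C=\#\Pic^0(C)(\F_q)$. Let $\Gamma(\Ade)^1$ be the subgroup on which all characters have absolute value $1$. For $g\in\Gamma(\Ade)^1$ put
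$$f_1(g)=q^{-\kappa}\,\#\{y\in\hU(F):\fc gy\in\cT(\cO)\},\qquad f_N(g)=\int_{[N]}f_1(gu)\,du.$$
These functions are invariant under $K$ on the left and under $\Gamma(F)$ on the right. They depend only on the class of $\fc$. For $g\in G_1(\Ade)$, each $y$ counted by $f_1(g)$ gives a section of $V_{P_g}$ of multidegree $\delta$. Each section arises from exactly one class $\fc$, and from $(q-1)^\rho$ points $y$. In particular
\begin{equation}\label{eq:param}
q^{-\kappa}\,\#U_\delta(\F_q)=(q-1)^{-\rho}\sum_{\fc}f_1(1).
\end{equation}
All estimates below are uniform in $\fc$.

\subsection{A mass formula}

For $\beta\in\Pic(H)$ and $y\in\hU(F_v)$, let $e_\beta(y)$ be the root of unity given by the local invariant of $\beta(y)$. It is invariant under $(G\times S)(F_v)$, and equal to $1$ on $\hU(\cO_v)$. At a contact of type $\alpha$, it is the value of the residue of $\beta$ at the Frobenius of the point of $D_\alpha^\circ$. For an adelic point we take the product over all places.

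\begin{lemma}\label{lm:mass}
Assume that $H\subset N$, and put $Y=N/H$. For every nonnegative measurable function $\Phi$ on $Y(\Ade)$,
$$\int_{[N]}\sum_{y\in Y(F)}\Phi(uy)\,du=\int_{Y(\Ade)}\Phi(y)\sum_{\beta\in\Pic(H)}e_\beta(y)\,dy,$$
where $dy$ is the Tamagawa measure of an invariant volume form.
\end{lemma}

\begin{proof}
Let $\pi_1$ be the fundamental group of the semisimple quotient of $H$, a product of groups of roots of unity. Over $F$ and over $F_v$, the set $H^1$ of a simply connected group is trivial, and $H^1(\cdot,H)\to H^2(\cdot,\pi_1)$ is bijective (see \cite{Har75,Tha}). Split unipotent radicals play no role here. So the rational orbits of $N$ on $Y$ are indexed by $H^2(F,\pi_1)$, and the adelic orbits by $\bigoplus_vH^2(F_v,\pi_1)$. By the Brauer--Hasse--Noether theorem, an adelic orbit contains one rational orbit if all $e_\beta$ equal $1$ on it, and none otherwise.

By Weil's integration formula, the rational orbit of $y$ contributes the integral of $\Phi$ over its adelic orbit, multiplied by the ratio of the Tamagawa numbers of $N_y$ and $N$. Simply connected groups have Tamagawa number $1$ by \cite{GL}. Since $N_y$ is an inner form of $H$, Ono's formula \cite{Ono} shows that the ratio is $\#\Pic(H)$.
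\end{proof}

The torsor $\cT$ has a nowhere vanishing volume form $\omega$, of weight $\omega_V^{-1}$ under $S$. On $\hU$ it is the product of a $\Gamma$-invariant form and a monomial in the $s_\alpha$. Put $\mu_v=(1-q_v^{-1})^{-\#I}|\omega|_v$, and let $\mu$ be the product measure on
$$\cT_\delta=\{y\in\cT(\cO)\cap\hU(\Ade):\deg\operatorname{div}s_\alpha(y)=d_\alpha\text{ for all }\alpha\}.$$
Assume that $H\subset N$, and let $\pi_N:\hU\to\Gamma/N$ be the projection. Every $F$-point of $\Gamma/N$ lifts to $\Gamma(F)$, so Lemma \ref{lm:mass} applies to the fibres of $\pi_N$. We obtain, for functions $\varphi$ on $(\Gamma/N)(\Ade)^1$,
\begin{equation}\label{eq:unfold}
\int\varphi(g)f_N(g)\,dg=\sum_\beta\int_{\cT_\delta}\ \sum_{\gamma\in(\Gamma/N)(F)}\varphi\big(\pi_N(\fc^{-1}y)\gamma\big)\,e_\beta(y)\,d\mu(y).
\end{equation}
Here $dg$ is a left Haar measure for which $K$ has volume $q^{O(1)}$.

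\subsection{The main term}

For $\bn\in\N^I$, let $c_v^\beta(\bn)$ be the integral of $e_\beta\,\mu_v$ over the set of $y\in\cT(\cO_v)$ such that $\ord s_\alpha(y)=n_\alpha$ for all $\alpha$. Let $1_\alpha$ be the basis vectors of $\N^I$. There is $\varepsilon>0$ such that
\begin{equation}\label{eq:local}
c_v^\beta(0)=1+O(q_v^{-2}),\quad c_v^\beta(1_\alpha)=\epsilon_{\alpha\beta}\,q_v^{-1}+O(q_v^{-3/2}),\quad\sum_{|\bn|\geq2}|c_v^\beta(\bn)|\,q_v^{\varepsilon|\bn|}=O(q_v^{-3/2}),
\end{equation}
where $\epsilon_{\alpha\beta}$ is $1$ if $\beta$ is unramified along $D_\alpha$, and $0$ otherwise.

The first estimate holds because $G_1$ and $H$ have no characters, and $\hU$ has a complement of codimension at least $2$ in $\{\prod s_\alpha\neq0\}$. The second is the Lang--Weil estimate. For the third, the set where $\ord\prod s_\alpha\geq j$ has measure $O(q_v^{-2})$ if $j\geq2$. By Weierstrass preparation it also has measure $O(q_v^{-j/d})$, where $d$ bounds the multiplicities of $\sum D_\alpha$.

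We record three consequences of \eqref{eq:local}. The mass $\mu(\cT_\delta)$ is bounded independently of $q$. The set where $\ord_v\prod s_\alpha>j$ for some $v$ has mass $O(q^{1-\varepsilon j})$. The set where $y_v\notin\hU(\cO_v)$ at each of $l$ given places has mass $O(q^{-l})$.

\begin{prop}\label{prop:main}
For $\dep$ large in terms of $r$,
$$f_{G_1}(1)=q^{(1-g_C)(n+\rho)}\prod_v\frac{\#\cT(\F_{q_v})}{q_v^{\,n+\rho}}+O(q^{-r}).$$
\end{prop}

\begin{proof}
Apply Lemma \ref{lm:mass} to the fibres of $s:\hU\to\G_m^I$, with the form $\omega/ds$. The local integrals are invariant under $A(\cO_v)$, so we get
$$f_{G_1}(1)=q^{(1-g_C)(n+\rho-\#I)}(q-1)^{\#I}\sum_\beta\sum_{(E_\alpha)}\prod_vc_v^\beta\big((\ord_vE_\alpha)_\alpha\big).$$
Here $E_\alpha$ runs over the effective divisors in a class of degree $d_\alpha$ determined by $\fc$. We detect these classes by characters $\eta_\alpha$ of $\Pic^0(C)(\F_q)$, extended to $\Pic(C)$ by means of a divisor of degree one. The sum over $(E_\alpha)$ becomes a combination, with coefficients of modulus $h_C^{-\#I}$, of the coefficients of $\prod T_\alpha^{d_\alpha}$ in the series
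$$\prod_v\sum_{\bn}c_v^\beta(\bn)\prod_\alpha\big(\eta_\alpha(v)T_\alpha^{\deg v}\big)^{n_\alpha}=J_{\beta,\eta}(T)\prod_\alpha L(\eta_\alpha,T_\alpha/q)^{\epsilon_{\alpha\beta}}.$$
By \eqref{eq:local}, after decreasing $\varepsilon$, the function $J_{\beta,\eta}$ is holomorphic for $|T_\alpha|\leq q^{\varepsilon}$, and bounded there independently of $q$.

If $(\beta,\eta)$ is nontrivial, the factor of some index $\alpha$ is a polynomial, which is bounded on the same disc by Weil's theorem. Cauchy's formula, with $|T_\alpha|=q^\varepsilon$ and the other radii equal to $1/2$, bounds the coefficient by $O(q^{-\varepsilon d_\alpha})$.

If $(\beta,\eta)$ is trivial, the only poles are simple poles along the $T_\alpha=1$. The zeta function $Z_C$ satisfies $\lim_{T\to1}(1-T)Z_C(T/q)=h_Cq^{1-g_C}/(q-1)$. So the coefficient is
$$\Big(\frac{h_C\,q^{1-g_C}}{q-1}\Big)^{\#I}\prod_v(1-q_v^{-1})^{\#I}\sum_{\bn}c_v^0(\bn)+O(q^{-\varepsilon\min d_\alpha}).$$
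The local factor is $\#\cT(\F_{q_v})\,q_v^{-n-\rho}$, and the result follows.
\end{proof}

\subsection{The cusp}

Let $B_1=B\cap G_1=T_1\ltimes R_1$, with $T_1$ a torus and $R_1$ unipotent. By Harder's reduction theory \cite{Har69}, every class in $G_1(\cO)\backslash[G_1]$ has a representative $tu$, with $t\in T_1(\Ade)$ and $u\in R_1(\Ade)$, whose degree $\bd$ satisfies $\langle a,\bd\rangle\geq-2g_C$ for all simple roots $a$. Let $[G_1]_{\leq h}$ be the set of classes having such a representative with $|\bd|\leq h$, and $[G_1]_{>h}$ its complement. The former consists of bundles of bounded height, and the latter has measure $O(q^{O(1)-h})$. We use the same notation for the groups $N$.

\begin{lemma}\label{lm:tail}
For every $r$ there is $h$ such that $\int_{[N]_{>h}}f_1=O(q^{-r})$ whenever $\dep\geq0$.
\end{lemma}

\begin{proof}
The semisimple quotient of $N$ is a direct factor of that of $G_1$, and $f_1$ is nonnegative and $K$-invariant. At the cost of a factor $q^{O(1)}$ we may therefore assume that $N=G_1$. The contribution of the degree $\bd$ is then at most $q^{O(1)-\kappa}\,\#\cZ_\delta^{\bd}(\F_q)$, where points are weighted by their automorphisms.

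Fix the bundle defined by $t$, and the pull-back under $\sigma$ of a very ample line bundle. There are $q^{O(1)}$ choices. By Riemann--Roch, $u$ may be taken in an affine space whose dimension is at most linear in $|\bd|$. This space maps smoothly onto the stack of $B_1$-bundles lifting $t$, and the uniform average over it is the average over $R_1(\Ade)/R_1(F)$.

The pairs formed by $u$ and the projective coordinates of $\sigma$ make up an open subset of an affine scheme. This scheme is defined by equations of bounded degree, in a number of variables which is at most linear in $|\bd|$ for fixed $\delta$. By B\'ezout's inequality,
$$\#\cZ_\delta^{\bd}(\F_q)\leq C_\delta^{|\bd|}\,q^{\dim\cZ_\delta^{\bd}+O(1)},$$
with $C_\delta$ independent of $q$ and $\bd$. Part (2) of Proposition \ref{prop:cusp} makes the sum over all but finitely many $\bd$ equal to $O(q^{-r})$. For the remaining $\bd$ we spread out part (1).
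\end{proof}

\section{Hecke modifications and vanishing cycles}\label{sec:hecke}

In this section $\Gamma$ is any connected linear group over $k$, and $N$ is a connected normal subgroup. We fix $w\in C$. For $z\in C$, put $K_z=\Gamma(\cO_z)$.

\begin{defi}\label{def:slice}
A \emph{slice of order $m$} consists of the following data.
\begin{enumerate}
\item An element $\ell_w\in\Gamma(F_w)$ of order at most $m$.
\item A one-parameter group $h_c=\exp(c\phi X)\in N(F_w)$, $c\in\A^1$. Here $X\in\fn$ is nilpotent, and $\phi\in F$ has a pole of order at most $m$ at $w$.
\item Finitely many smooth irreducible varieties $Y_j$. Each carries a local system $\cL_j$ of rank one and finite order, a map $z_j:Y_j\to C\setminus\{w\}$, and an algebraic family of cosets $\ell_j(y)\in K_{z}\backslash\Gamma(F_{z})$ of order at most $m$, where $z=z_j(y)$.
\end{enumerate}
Each index $j$ must be of one of two kinds. It is \emph{fixed} if $z_j$ is constant and the image of $\ell_j$ modulo $N$ is constant. It is \emph{mobile} if $z_j$ is an open immersion and $\ell_j(z)=K_z\lambda(\varpi_z)$, for a cocharacter $\lambda$ of $N$ independent of $j$. If there are mobile indices, we require that $\ell_w=1$ and that $X$ lie in the sum of the positive weight spaces of $\lambda$.
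\end{defi}

Let $Y\subset\prod Y_j$ be the open subset where the $z_j$ are distinct, $d$ its dimension, and $\cL=\boxtimes\cL_j$. For $y\in Y$, let $\ell(y)$ be the adelic element with components $\ell_w$ at $w$, $\ell_j(y_j)$ at $z_j(y_j)$, and $1$ elsewhere. It is well defined up to $K$ away from $w$, and gives a bundle $P(y)$.

A tangent vector to $Y_j$ at $y_j$ gives, by differentiating $\ell_j$, a polar part of a section of $\fn_{P(y)}$ at $z_j$. We call it a \emph{move}. The point $y$ is \emph{$e$-free} if, for every effective divisor $E$ of degree $e$, no nonzero $\xi\in H^0(\fn_{P(y)}^\vee\otimes\omega_C(E))$ has zero residue against all the moves at points outside $E$. This is an open condition, since the pairs $(E,[\xi])$ vary in a proper family.

\begin{prop}\label{prop:slice}
For all $m$ and $r$ there is $e$ with the following property. Consider a slice of order $m$ which has an $e$-free point, an element $g\in\Gamma(\Ade)$ of height at most $m$, and an integer $m_0\leq m$. Let $p:\cX\to\A^1$ be the family of varieties
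$$\cX_c=\{(y,\gamma)\in Y\times\Gamma(F):h_c\,\ell(y)\,\gamma\in K(m_0)g\}.$$
Then $R^ip_!\cL$ is constant for $i>2(d-r)$.
\end{prop}

\begin{proof}
The fibres of $\cX\to Y\times\A^1$ are schemes of isomorphisms with $P_g$ respecting the level structure. Their dimension is at most a constant $a=a(m)$. Choose smooth compactifications $\overline Y_j$ to which the $z_j$ extend, and put $\overline Y=\prod\overline Y_j$. Let $\cG$ be the direct image with compact supports of $\cL$ on $\overline Y\times\A^1$. It lies in perverse degrees at most $d+2a+1$.

Fix $c_0\in\A^1$. The complex $\Phi$ of vanishing cycles of $\cG$ at $c_0$ lies in perverse degrees at most $d+2a$ \cite{BBD}. Put $t=2a+2r$. We shall show that the support of $\Phi$ has codimension greater than $t$ in $\overline Y$. Then $H^i(\overline Y,\Phi)=0$ for $i\geq2d+2a-t=2(d-r)$. As $\overline Y$ is proper and $c_0$ is arbitrary, $R^ip_!\cL$ is lisse on $\A^1$ for $i>2(d-r)$, and hence constant.

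An irreducible subvariety of codimension at most $t$ dominates $\prod_{j\notin J}\overline Y_j$ for some set $J$ of at most $t$ indices. It therefore contains a point $\bar y$ whose coordinates outside $J$ are those of an $e$-free point $y$. We add to $J$ the indices whose position at $\bar y$ coincides with that of an index of $J$, so that $\#J\leq2t$. It suffices to prove that $\Phi$ vanishes at $\bar y$.

Consider the divisor $\Sigma=w+\sum_{j\in J}z_j$, over a neighbourhood of $\bar y_J$ in $\prod_{j\in J}\overline Y_j$. Let $P'$ be the bundle defined by the $\ell_j$ with $j\notin J$ alone. Near $\bar y$ it is trivialised along $\Sigma$. The $\Gamma/N$-bundle which it induces does not depend on the coordinates outside $J$.

For an integer $m'$, let $\fB_{m'}$ be the stack of $\Gamma$-bundles trivialised on $m'\Sigma$ which lift this $\Gamma/N$-bundle and its trivialisation. It is smooth over the neighbourhood of $\bar y_J$, with relative tangent space $H^1(\fn_{P'}(-m'\Sigma))$. The bundle $P'$ defines a map $\psi_{m'}$ from a neighbourhood of $\bar y$ to $\fB_{m'}$.

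\emph{The map $\psi_{m'}$ is smooth at $\bar y$ if $e$ is large in terms of $m,m',t$.} Otherwise a nonzero section of $\fn_{P'}^\vee\otimes\omega_C(m'\Sigma)$ kills all the moves of index outside $J$. The bundles $P'$ and $P(y)$ differ by at most $2t+1$ modifications of order at most $m$. This contradicts the $e$-freeness of $y$.

Take $m'$ large in terms of $m$. Over the open set where $y_j\in Y_j$ for $j\in J$ and the points of $\Sigma$ are distinct, a point of $\fB_{m'}$ can be modified by $\ell_w$ and by the $\ell_j$ with $j\in J$. The result is a bundle with a level structure at $w$. We take the direct image with compact supports of the constant sheaf on its scheme of isomorphisms with $P_g$, tensor it with $\boxtimes_{j\in J}\cL_j$, and extend by zero. This gives a complex $\cG_0$ on $\fB_{m'}$. Near $\bar y$, the restriction of $\cG$ to $c=0$ is $\psi_{m'}^*\cG_0$, up to the lisse factor $\boxtimes_{j\notin J}\cL_j$.

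Let $\Sigma_w$ be the part of $\Sigma$ which specialises to $w$ at $\bar y$. It consists of $w$ and mobile points. The element $\ell_w^{-1}h_c\ell_w$ is defined on the formal neighbourhood of $\Sigma_w$ minus $w$. Regluing by it is an automorphism of the stack of bundles trivialised on the formal neighbourhood of $\Sigma$. For $m''$ large in terms of $m$ and $m'$, it induces a smooth map
$$\iota:\fB_{m''}\times\A^1\longrightarrow\fB_{m'}\times\A^1$$
over $\A^1$. This operation replaces $\ell_w$ by $h_c\ell_w$. It does not affect the modification at a mobile point $z$ of $\Sigma_w$: since $X$ has positive weights,
$$K_z\,\lambda(\varpi_z)\exp(c\phi X)=K_z\,\lambda(\varpi_z).$$
Hence, near $\{\bar y\}\times\A^1$ and up to a lisse factor, $\cG$ is the pull-back of $\cG_0\boxtimes\overline{\mathbf Q}_\ell$ under the smooth map $\iota\circ(\psi_{m''}\times\mathrm{id})$. Its vanishing cycles at $\bar y$ are zero.
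\end{proof}

The integer $e$ depends neither on the number of indices nor on the varieties $Y_j$. The conclusion is geometric, so it spreads out and applies to forms of slices over $\F_q$, in which Frobenius may permute the indices. The trace formula and Deligne's bounds give the following.

\begin{cor}\label{cor:slice}
For $\F_q$-forms of slices of order $m$ which have an $e$-free point and belong to a given family of finite type, the quantity
$$\frac1{\#Y(\F_q)}\sum_{(y,\gamma)\in\cX_c(\F_q)}\operatorname{tr}(\mathrm{Frob}_y\mid\cL)$$
is independent of $c\in\F_q$, up to $O(q^{-r})$.
\end{cor}

\section{Proof of the announced results}\label{sec:proof}

We return to the group $\Gamma$ of subsection \ref{ss:torsor}.

\subsection{A chain of normal subgroups}

Let $N_0$ be the smallest normal subgroup of $\Gamma$ containing $H$. Let $\Omega_\alpha$ be the smooth irreducible variety of jets, of a fixed large order, of arcs $y\in\cT(k[[t]])$ which have a contact of type $\alpha$.

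The map $\pi_{N_0}$ has an affine target, so it is regular on $\{\prod s_\alpha\neq0\}$, with poles of finite order along the $s_\alpha=0$. Hence the coset of $\pi_{N_0}(y)$ modulo $(\Gamma/N_0)(k[[t]])$ depends only on the jet of $y$. This defines a family of cosets indexed by $\Omega_\alpha$.

Let $\mathfrak M$ be the span of the moves of all these families. It consists of polar parts with coefficients in $\fg_1/\fn_0$, and it is stable under $\Gamma(k)$ and under changes of the parameter $t$. Using $t\partial_t$ and $t^2\partial_t$, we see that $\mathfrak M=\bigoplus_{j\geq1}t^{-j}\fm_j$, where $\fm_1\supset\fm_2\supset\cdots$ are ideals. An ideal of $\fg_1$ is algebraic. So there is a connected normal subgroup $N_1$ of $\Gamma$ with $\fn_1/\fn_0=\fm_1$, and we have
$$1\subset N_0\subset N_1\subset G_1 .$$

\begin{lemma}\label{lm:rigid}
Put $\overline\Gamma=\Gamma/N_1$, $\overline G_1=G_1/N_1$ and $\pi=\pi_{N_1}$.
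\begin{enumerate}
\item For each $\alpha$ there is a cocharacter $\lambda_\alpha$ of $\overline\Gamma$ such that $\pi(y)\in\overline\Gamma(k[[t]])\,\lambda_\alpha(t)$ for all arcs $y$ with a contact of type $\alpha$.
\item Let $\fu_\alpha$ be the sum of the positive weight spaces of $\lambda_\alpha$ in $\Lie\overline\Gamma$. For every field $L\supset k$, the group $\overline G_1(L)$ is generated by the $\exp(LX)$ with $X\in\fu_\alpha$, $\alpha\in I$.
\end{enumerate}
\end{lemma}

\begin{proof}
The torus $S$ commutes with $\Gamma$. It therefore acts on $\hU/N_1=\overline\Gamma$ by right translations, through a subtorus $S'$.

By the definition of $N_1$, the coset of $\pi(y)$ is constant on $\Omega_\alpha$. Let $\ell(t)$ be a representative. The coset is fixed by $t\mapsto ct$ and by $S'$, so $\ell(ct)s'=\kappa_0(c,s')\ell(t)$ for a cocycle $\kappa_0$ of the torus $\G_m\times S'$ with values in $\overline\Gamma(k[[t]])$. A torus has trivial $H^1$ with values in a pro-unipotent group, so we may choose $\ell$ such that $\kappa_0$ has constant values. Then $\lambda_\alpha(t)=\ell(1)^{-1}\ell(t)$ is a cocharacter which commutes with $S'$. This proves (1). It also shows that
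\begin{equation}\label{eq:rigid}
\pi=\pi_\alpha\cdot\lambda_\alpha(s_\alpha),
\end{equation}
where $\pi_\alpha$ is a map to $\overline\Gamma$ which is regular at the generic point of $s_\alpha=0$.

For $s'\in S'$, the map $\pi s'\pi^{-1}$ descends to $U$. By \eqref{eq:rigid} it is regular in codimension one on $V$, so it is constant. Hence $S'$ is central.

Put $\mathfrak w=\mathfrak s'+\sum\fu_\alpha$, and let $\xi$ be a linear form on $\Lie\overline\Gamma$ which vanishes on $\mathfrak w$. The $1$-form $\eta=\xi(\pi^{-1}d\pi)$ descends to $U$. By \eqref{eq:rigid},
$$\pi^{-1}d\pi=\Ad(\lambda_\alpha(s_\alpha))^{-1}(\pi_\alpha^{-1}d\pi_\alpha)+\lambda_\alpha\,\frac{ds_\alpha}{s_\alpha},$$
and the poles of the first term lie in $\fu_\alpha$. So $\eta$ has a logarithmic pole with constant residue $\xi(\lambda_\alpha)$ along $D_\alpha$. Therefore $d\eta$ is holomorphic on $V$, and thus zero. If all the residues vanish, then $\eta=0$ too.

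It follows that $\mathfrak w$ contains the derived algebra, and that the quotient by $\mathfrak w$ is spanned by the $\lambda_\alpha$. So the abelianisation of $\overline\Gamma$ is a torus, and $\Lie\overline G_1\subset\mathfrak w$. Since $\overline G_1$ has no central torus, we get $\Lie\overline G_1=\sum\fu_\alpha$.

Let $\Delta$ be the subgroup generated in (2). By what precedes, it contains $\overline G_1(k)$. Each simple factor of the semisimple quotient receives a nontrivial $\lambda_\alpha$. Then $\fu_\alpha$ contains root vectors of every length for that factor, in a suitable Levi subgroup. Conjugating by $\overline G_1(k)$, we find that $\Delta$ contains $M(L)$, for a Levi subgroup $M$ of $\overline G_1$.

Let $R_u$ be the unipotent radical. The image of $\Delta\cap R_u(L)$ in the abelianisation of $R_u(L)$ contains the $k$-points and is stable under $M(L)$. So it contains the nontrivial isotypic components. It also maps onto the trivial component, which is a quotient of $\overline G_1$. Since $R_u(L)$ is nilpotent, it is contained in $\Delta$.
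\end{proof}

\subsection{Independence of the twist}

\begin{prop}\label{prop:inv}
Let $(N,N')$ be one of the pairs $(1,N_0)$, $(N_0,N_1)$, $(N_1,G_1)$. For all $h$ and $r$, and for $\dep$ large, we have $f_N(u)=f_N(1)+O(q^{-r})$ uniformly for $u\in[N']_{\leq h}$.
\end{prop}

\begin{proof}
We work in $\overline\Gamma=\Gamma/N$, to which $K$ and $K(m)$ now refer. The \emph{mass} of a set is its measure for $f_N(g)\,dg$ modulo $\overline\Gamma(F)$, restricted to the classes which come from $G_1(\Ade)$. By section \ref{sec:averages}, the total mass is $O(q^{O(1)})$.

\smallskip
\emph{Step 1: localisation.} Fix a set $\Sigma_0$ of $l$ rational places, where $l$ is a large constant chosen later. Choose $\fc$ in its class so that it has bounded order at each place and is trivial on $\Sigma_0$. This is possible because, for $q$ large, every divisor class is a difference of reduced divisors avoiding $\Sigma_0$.

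We split the count defining $f_N$ according to the set $\Sigma$ of places $v\in\Sigma_0$ where $(gy)_v\in\hU(\cO_v)$. The part with $\Sigma=\varnothing$ has mass $O(q^{O(1)-l})$ and may be neglected. Fix $\Sigma\neq\varnothing$ and $w\in\Sigma$, and let $\nu$ be the corresponding part of the measure $f_N(g)\,dg$.

By Lang's theorem, $\hU(\cO_w)=\Gamma(\cO_w)y_0$. So $\nu$ is the average under $K_w$ of the measure $\nu^w$ obtained by imposing $(gy)_w=y_0$. We call a nilpotent element $X$ \emph{admissible} if it lies in $\fn'/\fn$ for the first two pairs, or in some $\fu_\alpha$ for the third. We shall prove the following claim.

\smallskip
\emph{Claim. Let $m_0$ and $r'$ be given. Let $h_c=\exp(c\phi X)\in\overline\Gamma(F_w)$, where $X$ is admissible and $\phi$ has a pole of order at most $m_0$. Let $g\in K\,G_1(\Ade)$ have height at most $m_0$. If $l$ and $\dep$ are large, then}
$$\nu^w\big(h_c^{-1}K(m_0)g\big)=\nu^w\big(K(m_0)g\big)+O(q^{-r'}).$$

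\emph{Step 2: the claim implies the proposition.} The class $u$ has a representative which is a product of a bounded number of elements of one-parameter unipotent subgroups, with parameters of bounded height. Approximate the parameters by rational functions with poles of bounded order at $w$, using Riemann--Roch. This shows that $u$ has a representative in $N'(F_w)$ of bounded order.

Modulo any given congruence subgroup, an element of $(N'/N)(F_w)$ of bounded order is a product of a bounded number of elements $h_c$ of bounded order. Indeed, this holds at the generic point of any family of such elements, by Lemma \ref{lm:rigid} for the third pair and by unipotent generation for the other two. One concludes by noetherian induction and spreading out.

A set of bounded height and bounded level is a union of $q^{O(1)}$ cosets as in the claim. So its $\nu^w$-measure is invariant, up to $O(q^{O(1)-r'})$, under such elements. Take $m$ bounded with $u^{-1}K(m)u\subset K$. For $k_1\in K_w$, the element $k_1uk_1^{-1}$ of $N'(F_w)$ carries $k_1u^{-1}K(m)u$ to $k_1K(m)u$. Averaging over $k_1$ gives $\nu^w(Ku)=\nu^w(K)+O(q^{O(1)-r'})$. The measures $\nu$ and $\nu^w$ agree on $K$-invariant sets, and the proposition follows by summing over $\Sigma$.

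\smallskip
\emph{Step 3: decomposition into slices.} We write $\nu^w$ as an integral of measures attached to slices.

(a) \emph{The pair $(1,N_0)$.} The algebra $\mathfrak h$ is generated by nilpotent elements $X_1,\dots,X_j$ which are weight vectors for a maximal torus of $G_{x_0}$. Assign them cyclically to the places $v\in\Sigma_0$, and write $X_v$ for the one assigned to $v$. We impose $(gy)_v=y_0$ at all $v\in\Sigma$. This does not change the measure of the sets in the claim.

The resulting measure is invariant under left translation by $H(F_v)$ for $v\in\Sigma$, since $H$ fixes $y_0$ and is unimodular. It is therefore an integral of uniform measures on the sets
$$\Big\{\prod_{v\in\Sigma\setminus\{w\}}\exp(c_vX_v/\varpi_v)\cdot g'\ :\ c_v\in\F_q\Big\}.$$
Only those with $g'$ of bounded height contribute to the claim. They are slices for $(\Gamma,N_0)$ with fixed indices. We have $Y_j=\A^1$ at the places of $\Sigma\setminus\{w\}$, and $Y_j$ is a point at the other poles of $g'$.

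For the other two pairs we use \eqref{eq:unfold}, with $y_w=y_0$. We discard the $y$ for which $\ord_v\prod s_\alpha$ exceeds a large constant at some place. By \eqref{eq:local} their mass is as small as required. The components of $\pi_N(\fc^{-1}y)$ then have bounded order. They are integral outside the support of $\fc$ and the zeros of the $s_\alpha$. From now on we only count as contacts those outside $\Sigma_0$ and the support of $\fc$.

(b) \emph{The pair $(N_0,N_1)$.} We fix the positions and the types of the contacts, and let their jets vary. We fix $y_v$ on $\Sigma_0$, on the support of $\fc$, and at the other zeros of the $s_\alpha$. At the remaining places we integrate. For each $\beta$ this gives a slice for $(\Gamma/N_0,N_1/N_0)$ with fixed indices. At a geometric point of contact of type $\alpha$ we have $Y_j=\Omega_\alpha$, and $\cL_j$ is given by the residue of $\beta$. The other $Y_j$ are points.

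(c) \emph{The pair $(N_1,G_1)$, with $X\in\fu_\alpha$.} We let the contacts of type $\alpha$ move, fixing only their degrees as closed points. We fix $y_v$ on $\Sigma_0$, on the support of $\fc$, and at the other zeros of all the $s_{\alpha'}$. Everything else is integrated out. The local integrals at the places which are not fixed depend only on their degrees, so the positions are uniformly distributed. By Lemma \ref{lm:rigid}, we obtain a slice for $\Gamma/N_1$ and the normal closure of $\lambda_\alpha$. Its mobile indices are the geometric points of contact of type $\alpha$.

In each case the slices have order at most some $m$ depending only on $m_0$ and $r'$. For fixed $\delta$ they form a family of finite type, and their total weight is $O(q^{O(1)})$. Choose $e$ by Corollary \ref{cor:slice}. Then the slices which have an $e$-free point satisfy the claim. Whether a slice has one does not depend on $\beta$, so for the other slices we may sum over $\beta$ again. It remains to show that the points which are not $e$-free have mass $O(q^{-r''})$, for any given $r''$.

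\smallskip
\emph{Step 4: points which are not free.} By Lemma \ref{lm:mass}, this mass is, up to a factor $q^{O(1)}$, the integral over $[G_1]$ of $q^{-\kappa}$ times the number of non-free sections of $V_P$. In case (a) the sections carry frames at the places of $\Sigma$, and we average over the frames. By Lemma \ref{lm:tail} we may assume that $P$ has bounded height. It then suffices to show, over $k$, that the non-free locus contains no family of bounded defect when $l$ and $\dep$ are large.

Suppose that it contains one. The pair $(E,\xi)$ witnessing non-freeness depends on a bounded number of parameters, so we may assume that it is constant. Here $\xi$ is a nonzero section of the dual of the relevant ideal, twisted by $P$ and by $\omega_C(E)$.

In case (a), the ideals generated by the $X_i$ span $\fn_0$. So $\xi$ is nonzero on the ideal generated by some $X_i$, and its restriction to that ideal has a bounded number of zeros. By Corollary \ref{cor:jets}(1), the value of the section and the frame are general at all but a bounded number of places of $\Sigma_0$. These bounds do not depend on $l$. So for $l$ large there is such a place $v\neq w$, with $X_v=X_i$, which is neither in $E$ nor among these zeros. The move at $v$ is proportional to a general conjugate of $X_i$, divided by $\varpi_v$. It is not killed by $\xi$.

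In case (b), the moves at a point $z$, for all types and all jets, span a space containing $\varpi_z^{-1}\fm_1$. In case (c), the move at a contact $z$ is a conjugate of $\lambda_\alpha$ divided by $\varpi_z$. By equivariance all conjugates occur as the jet varies, and they span the ideal. In both cases there is a type for which $\xi$ fails to kill the moves on a dense open set of pairs (point, jet). By Corollary \ref{cor:jets}(2), the general member of the family has a contact in this open set, outside $E$, $\Sigma_0$ and the support of $\fc$.

In every case this contradicts the choice of $\xi$. The claim is proved.
\end{proof}

\subsection{End of the proof}

Let $(N,N')$ be one of the three pairs. We have $f_{N'}(1)=\int_{[N']}f_N(u)\,du$. Given $r$, choose $h$ such that the measure of $[N']_{>h}$ and the integral of $f_N$ over it are both $O(q^{-r})$. This is possible by Lemma \ref{lm:tail}, applied to $N$ and to $N'$: since $f_N$ is an average over $[N]$, its integral is bounded using the part where the bundle induced on $N'/N$ is unstable, and the measure of $[N]_{>h}$. Proposition \ref{prop:inv} then gives $f_{N'}(1)=f_N(1)+O(q^{O(1)-r})$. As $r$ is arbitrary, we conclude that
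$$f_1(1)=f_{G_1}(1)+O(q^{-r})$$
for $\dep$ large in terms of $r$.

We insert this and Proposition \ref{prop:main} into \eqref{eq:param}. There are $h_C^\rho$ classes $\fc$, and $\#\cT(\F_{q_v})=(q_v-1)^\rho\,\#V(\F_{q_v})$. We obtain \eqref{eq:goal}, and hence part (1) of Theorem \ref{thm:main}.

For part (2), note that the wedge product of $n$ general vector fields of $\fg$ is a nonzero section of $\omega_V^{-1}$, which is a nontrivial bundle. So $\dep$ and $\kappa(\delta)$ are comparable on $\Lambda$. Choose $a$ such that $(1-z^a)^\rho\sum_{\delta\in\Lambda}z^{\kappa(\delta)}$ is a polynomial. Its value at $z=1$ is $a^\rho\alpha(\Lambda)$. By part (1), the series
$$\sum_{\delta\in\Lambda}\big([U_\delta]-\tau(V)\,\LL^{\kappa(\delta)}\big)\,T^{\kappa(\delta)}$$
converges at $T=\LL^{-1}$. Its product with $(1-(\LL T)^a)^\rho$ therefore converges to zero there, and part (2) follows.\qed

\end{document}
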